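\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Tg}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\vb}{\boldsymbol{b}}\newcommand{\vc}{\boldsymbol{c}}
\newcommand{\ve}{\boldsymbol{e}}\newcommand{\vg}{\boldsymbol{g}}
\newcommand{\vh}{\boldsymbol{h}}\newcommand{\vu}{\boldsymbol{u}}
\newcommand{\vv}{\boldsymbol{v}}\newcommand{\vx}{\boldsymbol{x}}
\newcommand{\vy}{\boldsymbol{y}}\newcommand{\vz}{\boldsymbol{z}}
\newcommand{\vxi}{\boldsymbol{\xi}}\newcommand{\vze}{\boldsymbol{\zeta}}
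\newcommand{\vo}{\boldsymbol{0}}
\newcommand{\mA}{\boldsymbol{A}}\newcommand{\mG}{\boldsymbol{G}}
\newcommand{\mH}{\boldsymbol{H}}\newcommand{\mI}{\boldsymbol{I}}
\newcommand{\mL}{\boldsymbol{L}}\newcommand{\mM}{\boldsymbol{M}}
\newcommand{\mN}{\boldsymbol{N}}\newcommand{\mT}{\boldsymbol{T}}
\newcommand{\mU}{\boldsymbol{U}}

\begin{document}
\title{The Gradient Complexity of Self-Concordant Barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study linear optimization over a convex body $K\subseteq\R^n$ that is
accessible only through the gradient of a $\nu$-self-concordant barrier,
queried inside $K$. We give a path-following method that makes
$\Ot((n+\sqrt{n\nu})\log(1/\eps))$ queries and runs in expected time
$\Ot((n^3+(n+\sqrt{n\nu})\Tg)\log(1/\eps))$, where $\Tg\ge n$ is the cost of a
query. The earlier method of Vladu requires strong self-concordance and spends
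$n^2$ additional operations per query. We remove that hypothesis and, for
$\nu>n$, reduce the additional work by a factor of $\min\{n,\sqrt{\nu/n}\}$, up
to logarithms.

We also show that:
\begin{itemize}
\item For the logarithmic barriers of linear, second-order cone and
semidefinite programming, $\Ot(n\log(1/\eps))$ queries suffice, so $\nu$ enters
only through logarithms. The same holds for every barrier if the oracle can
report that a point is infeasible.
\item For $\nu$ above an absolute constant and polynomially small $\eps$, every
deterministic method needs $\Omega((n/\log n+\sqrt{\nu})\log(1/\eps))$ queries,
even if it is given the analytic center and the Hessian there. Our query bound
is therefore optimal up to a factor $O(\log^2 n)$ when $\nu\le n$.
\end{itemize}
For general barriers with $\nu>n$, a gap between $n+\sqrt\nu$ and $\sqrt{n\nu}$
remains.
\end{abstract}

\section{Introduction}

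Interior point methods optimize a linear function over a convex body by
following the minimizers of a barrier. With a $\nu$-self-concordant barrier they
take about $\sqrt\nu\log(1/\eps)$ Newton steps \cite{NN94}, each of which uses
the Hessian. In many problems, semidefinite programming among them, a Hessian
costs far more than a gradient. In dimension $n$ it can be recovered from $n+1$
gradients by finite differences, which leads to about $n\sqrt\nu\log(1/\eps)$
gradient evaluations overall.

Vladu \cite{Vla23} showed how to do better. He carries the adaptive
preconditioner of Dunagan and Harvey \cite{DH07} along the central path, and
obtains running time $\Ot((n^2+\Tg)\sqrt{n\nu}\log(1/\eps))$, where $\Tg$ is the
cost of one gradient. To this one adds $\Ot(n)$ iterations for learning the
first Hessian. The analysis needs the barrier to be \emph{strongly}
self-concordant \cite{LLV20}, which means that the Hessian moves slowly in
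Frobenius norm and not merely in spectral norm. Multiplying an arbitrary barrier
by $n$ enforces this, but brings the count back to $n\sqrt\nu$. This leaves a
basic question.

\begin{center}
\emph{How many gradients of a self-concordant barrier does it take to optimize
over its domain?}
\end{center}

\subsection{Our Results}

Throughout, $\Ot(\cdot)$ hides powers of $\log(n\nu)$. The gradient of a barrier
exists only in the interior of its domain, so unless we say otherwise an
algorithm may query only there. Our main result applies to all self-concordant
barriers.

\begin{thm}[informal]\label{thm:main-inf}
Given a gradient oracle for a $\nu$-self-concordant barrier for
$K\subseteq\R^n$, linear optimization over $K$ takes
$\Ot((n+\sqrt{n\nu})\log(1/\eps))$ queries and expected time
$\Ot((n^3+(n+\sqrt{n\nu})\Tg)\log(1/\eps))$.
\end{thm}

For $\nu\ge n$ this replaces the term $n^{2.5}\sqrt\nu$ in the running time of
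\cite{Vla23} by $n^3$. For the universal barrier it gives time
$\Ot((n^3+n\Tg)\log(1/\eps))$ from the bound $\nu\le n$ \cite{LY21} alone,
without the progress on the KLS conjecture that \cite{Vla23} invokes.

\paragraph{Removing the barrier parameter.}
The usual logarithmic barriers are \emph{real-rooted}
(Definition~\ref{def:rr}), and this permits long steps. So does a \emph{domain
test}, that is, an oracle that accepts infeasible queries and reports them as
such.

\begin{thm}[informal]\label{thm:rr-inf}
If the barrier is real-rooted, or the oracle has a domain test, then
$\Ot(n\log(1/\eps))$ queries and expected time $\Ot((n^3+n\Tg)\log(1/\eps))$
suffice.
\end{thm}

For a polytope with $m$ facets, the number of queries drops from $\Ot(\sqrt{nm})$
to $\Ot(n)$. For semidefinite programs, the $\log\det$ barrier no longer has to
be rescaled as in \cite{Vla23}. The resulting time equals that of cutting plane
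methods \cite{JLSW20}, so we claim no new record for solving such programs.

\paragraph{Lower bounds.}
We show that a term linear in $n$ is necessary, and that without a domain test
so is some polynomial dependence on $\nu$.

\begin{thm}[informal]\label{thm:lb-inf}
Deterministic algorithms need $\Omega(n\log(1/\eps)/\log n)$ queries, even for
$\nu=O(1)$ and with a domain test. Without a domain test they also need
$\Omega(\sqrt\nu\log(1/\eps))$ queries.
\end{thm}

Our algorithms have deterministic versions with the same query bounds. Up to
logarithmic factors, the deterministic gradient complexity is therefore
$n\log(1/\eps)$ when $\nu\le n$, a range in which every convex body has a
barrier. With a domain test the same is true for all $\nu$. The lower bound
holds even if the initial Hessian is known. In that situation \cite{Vla23} needs
only $\Ot(\sqrt{n\nu}\log(1/\eps))$ queries, so for $\nu\ll n$ strong
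self-concordance really does make the problem easier.

\begin{table}[h]\small\centering
\begin{tabular}{|l|l|c|c|}
\hline
Reference & Barriers & Queries & Other arithmetic\\\hline
\cite{NN94}, finite differences & all & $n\sqrt\nu$ & $n^\omega\sqrt\nu$\\\hline
\cite{Vla23} & strongly self-concordant & $n+\sqrt{n\nu}$ & $n^3+n^{2.5}\sqrt\nu$\\\hline
Theorem~\ref{thm:main-inf} & all & $n+\sqrt{n\nu}$ & $n^3+n^{1.5}\sqrt\nu$\\\hline
Theorem~\ref{thm:rr-inf} & real-rooted, or domain test & $n$ & $n^3$\\\hline
Theorem~\ref{thm:lb-inf} (lower bound) & all & $n+\sqrt\nu$ & \\\hline
\end{tabular}
\caption{Linear optimization with a gradient oracle for a barrier. Logarithmic
factors, including $\log(1/\eps)$, are omitted, and $\omega$ is the exponent of
matrix multiplication.}
\end{table}

\paragraph{What we do not prove.}
One would like the query complexity for every pair $(n,\nu)$. For general
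barriers with $\nu>n$ and no domain test, we only place it between $n+\sqrt\nu$
and $\sqrt{n\nu}$. We were able neither to attain the former nor to rule it out.
Also, we count exact arithmetic operations, and our $n^3$ term relies on
randomization and fast matrix multiplication through \cite{JLSW20}. The
deterministic version has $n^{\omega+1}$ in its place. The method of
\cite{Vla23} is deterministic and uses only rank-one updates.

\subsection{Our Techniques}

\paragraph{Cutting planes from a line search.}
We do not track the Hessian, which for a general barrier may change by a
constant factor in all $n$ directions at every step. Instead we halve the
centrality parameter at once, and recenter with a cutting plane method. Its
query point $\vz$ may be infeasible. So we walk toward $\vz$ from the current
iterate, and stop when the objective stops decreasing. The gradient there is a
valid cut for $\vz$.

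\paragraph{Paying for the walks.}
A walk must take short steps to stay feasible, and its cost is its length in the
Hessian metric. The key fact is that a walk which lowers the objective by
$\Delta$ has length $\Ot(1+\sqrt\Delta)$. Recentering takes $\Ot(n)$ walks, and
together they lower the objective by $O(\nu)$. By Cauchy--Schwarz their total
length is $\Ot(n+\sqrt{n\nu})$. Matrix computations are needed only once per
walk, which accounts for the improved running time.

\paragraph{Hard barriers.}
For the lower bound we build a tube whose ellipsoidal cross-sections shrink
toward the optimum. The shape and center of the cross-section may drift slowly,
while the barrier parameter stays constant. Each time the tube shrinks by a
polynomial factor, this leaves room to hide the center behind a fresh linear
system that takes $\Omega(n)$ queries to solve.

\subsection{Related Work}

\paragraph{Cutting plane methods.}
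With a separation oracle, $\Ot(n)$ calls suffice \cite{Vai96,LSW15,JLSW20}, and
this is optimal \cite{NY83}. Separating at a point between a feasible point and
the proposed query is the idea of in-out separation \cite{BN07} and of
projective cutting planes \cite{Por20}. Our contribution is the amortized cost
of reaching that point with barrier gradients. The domain test case of
Theorem~\ref{thm:rr-inf} is a direct consequence of this idea and bisection.
Domain tests for self-concordant functions also appear in \cite{CBP21}.

\paragraph{Interior point and quasi-Newton methods.}
Lengths of curves in the Hessian metric are studied in \cite{NN08}. Reusing
curvature information to save gradient evaluations is the theme of
\cite{DH07,Vla23,DCJ23,MP26}. Our long steps for real-rooted barriers adapt the
method of Louis and Vempala \cite{LV16}, who locate the extreme root of a
real-rooted polynomial with finite differences of logarithmic order.

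\paragraph{Lower bounds.}
Allamigeon, Gaubert and Vandame \cite{AGV22} bound from below the number of
iterations of methods that stay near a central path. Our bounds concern
arbitrary deterministic algorithms with a gradient oracle. They use the
resisting rotations and tridiagonal quadratics of \cite{NY83,Nes18}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Self-Concordant Barriers}

Let $K\subseteq\R^n$ be compact and convex with nonempty interior. For a convex
$C^3$ function $\phi$ on $\intr K$, write $\mH_{\vy}=\nabla^2\phi(\vy)$. For a
positive definite $\mA$, let $\|\vh\|_{\mA}=\ip{\vh}{\mA\vh}^{1/2}$. We
abbreviate $\|\cdot\|_{\vy}=\|\cdot\|_{\mH_{\vy}}$ and
$\|\cdot\|_{\vy}^*=\|\cdot\|_{\mH_{\vy}^{-1}}$.

\begin{defn}[$\nu$-self-concordant barrier]
The function $\phi$ is a $\nu$-self-concordant barrier for $K$ if it tends to
$\infty$ at $\partial K$ and, for all $\vy\in\intr K$ and $\vh\in\R^n$,
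\[
|D^3\phi(\vy)[\vh,\vh,\vh]|\le2\|\vh\|_{\vy}^3,\qquad
|\ip{\nabla\phi(\vy)}{\vh}|\le\sqrt\nu\,\|\vh\|_{\vy}.
\]
\end{defn}

In this case $\nu\ge1$ and $\mH_{\vy}\succ0$. We use four standard facts
\cite[Chapter 5]{Nes18}. Here $\vx\in\intr K$, $r=\|\vy-\vx\|_{\vx}$, and $f$ is
$\phi$ plus a linear function.
\begin{enumerate}
\item[(F1)] If $r<1$, then $\vy\in\intr K$ and
$(1-r)^2\mH_{\vx}\preceq\mH_{\vy}\preceq(1-r)^{-2}\mH_{\vx}$.
\item[(F2)] If $\vy\in\intr K$, then
$\ip{\nabla\phi(\vy)-\nabla\phi(\vx)}{\vy-\vx}\ge r^2/(1+r)$.
\item[(F3)] If $\vy\in K$, then $\ip{\nabla\phi(\vx)}{\vy-\vx}\le\nu$.
\item[(F4)] If $\lambda=\|\nabla f(\vx)\|_{\vx}^*$, then
$f(\vx)-\min f\ge\lambda-\log(1+\lambda)$.
\end{enumerate}
The three lemmas of this section are routine, and we prove them in
Appendix~\ref{app:prelim}.

\begin{lem}\label{lem:contain}
If $\vx\in\intr K$ and $\vy\in K$, then
$\|\vy-\vx\|_{\vx}\le4\nu-\ip{\nabla\phi(\vx)}{\vy-\vx}$. In particular, if
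$\vx\pm\vh\in K$ then $\|\vh\|_{\vx}\le4\nu$.
\end{lem}

We say that $\mA$ \emph{approximates} $\mH$ if
$\frac12\mH\preceq\mA\preceq\frac32\mH$.

\begin{lem}\label{lem:hess}
Given $\vy\in\intr K$, $\mA\succ0$ and $\kappa\ge1$ with
$\kappa^{-1}\mA\preceq\mH_{\vy}\preceq\kappa\mA$, we can compute an
approximation of $\mH_{\vy}$ with $n+1$ queries in $\intr K$ and $O(n^3)$
operations.
\end{lem}

\subsection{The Problem and the Central Path}

The input consists of $\vc\ne\vo$, the parameter $\nu$, an accuracy
$\eps\in(0,1/2)$, a point $\vy_0$ with $\|\nabla\phi(\vy_0)\|_{\vy_0}^*\le1/8$,
and a number $\kappa$ with $\kappa^{-1}\mI\preceq\mH_{\vy_0}\preceq\kappa\mI$.
These assumptions are implied by those of \cite{Vla23}, and our bounds do not
depend on $\kappa$. An \emph{$\eps$-solution} is a point $\vy\in K$ with
\[
\ip{\vc}{\vy}\le\min_K\ip{\vc}{\cdot}+\eps W,\qquad\text{where }
W=\max_K\ip{\vc}{\cdot}-\min_K\ip{\vc}{\cdot}.
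\]
Let $g_\mu(\vy)=\ip{\vc}{\vy}/\mu+\phi(\vy)$. We call $\vy$
\emph{$\mu$-central} if $\|\nabla g_\mu(\vy)\|_{\vy}^*\le1/4$.

\begin{lem}\label{lem:central}
Let $\vx_0$ be $\mu$-central. Then
$\ip{\vc}{\vx_0}\le\min_K\ip{\vc}{\cdot}+3\nu\mu$. Moreover, $f=g_{\mu/2}$ and
its minimizer $\vx^\star$ satisfy
\[
\|\vx^\star-\vx_0\|_{\vx_0}\le8\nu,\qquad f(\vx_0)-f(\vx^\star)\le5\nu,\qquad
\|\nabla f(\vx_0)\|_{\vx_0}^*\le\tfrac12+\sqrt\nu.
\]
\end{lem}

\subsection{Cutting Plane Methods}

We use cutting plane methods as a black box, in the following form.

\begin{thm}[\cite{Vai96,JLSW20}]\label{thm:cpm}
Given $0<r\le R/2$, there is a method that queries at most $M=O(n\log(nR/r))$
points $\vz\in\R^n$, and receives for each a vector $\vg\ne\vo$. When it stops,
no Euclidean ball of radius $r$ inside the ball of radius $R$ about the origin
lies in all the halfspaces $\{\vu:\ip{\vg}{\vu-\vz}\le0\}$. The method of
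\cite{Vai96} is deterministic and uses $O(n^\omega M)$ operations. The method of
\cite{JLSW20} is randomized, uses $O(n^2M)$ operations, and meets the guarantee
with high probability.
\end{thm}

Both methods treat each reply as an arbitrary halfspace through the query, so
replies may depend on earlier queries.

\section{Line Search inside the Domain}\label{sec:line}

Let $f$ be $\phi$ plus a known linear function, and fix $\delta=1/500$. In this
section we are given $\vx\in\intr K$, a possibly infeasible point $\vz$, and a
number $P\ge2$ such that
\begin{equation}\label{eq:promise}
\|\vz-\vx\|_{\vx}\le P,\qquad|\ip{\nabla f(\vx)}{\vz-\vx}|\le P.
\end{equation}
Let $\psi(t)=f(\vx+t(\vz-\vx))$. Evaluating $\psi'$ takes one query and $O(n)$
operations.

\begin{defn}[bracket]
A bracket is a pair $0\le a\le b\le1$ such that $\vx+b(\vz-\vx)\in\intr K$ and
\[
\psi(a)\le\psi(0),\qquad\psi(a)\le\psi(b)+\delta,\qquad(1-b)\psi'(b)\ge0.
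\]
\end{defn}

If $\psi'(0)\ge0$, then $(0,0)$ is a bracket. If $\vz\in\intr K$ and
$\psi'(1)<0$, then $(1,1)$ is a bracket. Finally, by convexity, any two points
$0\le a<b\le1$ in the domain of $\psi$ form a bracket if
\begin{equation}\label{eq:bracket}
\psi'(a)<0\le\psi'(b)\qquad\text{and}\qquad(b-a)|\psi'(a)|\le\delta.
\end{equation}

\subsection{Short Steps}

The following inequality is the source of our bound.

\begin{lem}[length of a descent]\label{lem:length}
If $0\le a\le1$ and $\psi'\le0$ on $[0,a]$, then
\[
\int_0^a\sqrt{\psi''(t)}\,dt\le1+\sqrt{(\psi(0)-\psi(a))\log P}.
\]
\end{lem}
\begin{proof}
Let $\tau$ be the last point of $[0,a]$ at which $\psi'\le-1$, or $0$ if there
is none. Since $|\psi'(0)|\le P$, Cauchy--Schwarz gives
\[
\int_0^\tau\sqrt{\psi''}\le
\Big(\int_0^\tau|\psi'|\Big)^{1/2}\Big(\int_0^\tau\frac{\psi''}{|\psi'|}\Big)^{1/2}
\le\sqrt{(\psi(0)-\psi(a))\log P}.
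\]
It also gives
$\int_\tau^a\sqrt{\psi''}\le\sqrt{(a-\tau)(\psi'(a)-\psi'(\tau))}\le1$.
\end{proof}

Algorithm~\ref{alg:walk} uses the secant of each step to choose a safe length
for the next one.

\begin{algorithm}[h]
\begin{algorithmic}[1]
\Procedure{Walk}{$\vx,\vz,P$}
\If{$\psi'(0)\ge0$} \Return $(0,0)$ \EndIf
\State $t_0=0$, $t_1=1/(30P)$
\For{$j=1,2,\dots$}
\If{$\psi'(t_j)\ge0$} \Return $(t_{j-1},t_j)$ \EndIf
\If{$t_j=1$} \Return $(1,1)$ \EndIf
\State $G_j=\sqrt{(\psi'(t_j)-\psi'(t_{j-1}))/(t_j-t_{j-1})}$
\State $t_{j+1}=\min\{1,\ t_j+1/(30G_j)\}$
\EndFor
\EndProcedure
\end{algorithmic}
\caption{Line search with feasible queries.\label{alg:walk}}
\end{algorithm}

\begin{lem}\label{lem:walk}
Algorithm~\ref{alg:walk} queries only points of $\intr K$, and returns a bracket
$(a,b)$ after $O\big(1+\sqrt{(\psi(0)-\psi(a))\log P}\big)$ queries.
\end{lem}
\begin{proof}
Let $\ell_j=(t_j-t_{j-1})\sqrt{\psi''(t_{j-1})}$. We claim that $\ell_j\le1/25$
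for all $j$. By \eqref{eq:promise}, $\ell_1\le1/30$. If $\ell_j\le1/25$, then by
(F1) the point at $t_j$ is interior, and $\sqrt{\psi''}$ varies on
$[t_{j-1},t_j]$ by a factor of at most $(25/24)^2<1.1$. By the mean value
theorem, $G_j$ is a value of $\sqrt{\psi''}$ on this interval. Hence
$\ell_{j+1}\le1.1/30<1/25$, which proves the claim. The same argument shows that
$\ell_{j+1}\ge1/33$ unless $t_{j+1}=1$.

If the algorithm returns $(t_{j-1},t_j)$, then \eqref{eq:bracket} holds, because
\[
(t_j-t_{j-1})|\psi'(t_{j-1})|\le(t_j-t_{j-1})(\psi'(t_j)-\psi'(t_{j-1}))
\le\frac{\ell_j^2}{(1-\ell_j)^2}\le\frac1{576}<\delta.
\]
Every step except the first and the last lies in the interval where $\psi'<0$,
and by (F1) contributes at least $\frac{24}{25}\cdot\frac1{33}>\frac1{35}$ to
$\int\sqrt{\psi''}$. Lemma~\ref{lem:length} therefore shows that the algorithm
terminates, within the stated number of queries.
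\end{proof}

\subsection{Long Steps}

\begin{defn}[real-rooted barrier]\label{def:rr}
A barrier $\phi$ is real-rooted if for every $\vx\in\intr K$ and $\vh\in\R^n$
there are a real $\alpha$, finitely many reals $\rho_i$ and weights $w_i\ge1$
such that
\[
\phi(\vx+t\vh)=\phi(\vx)+\alpha t-\sum_iw_i\log(1-\rho_it)
\qquad\text{whenever }\vx+t\vh\in\intr K.
\]
\end{defn}

This includes $-\log p$ for any polynomial $p$ that has only real roots on every
line meeting $\intr K$. So it covers the logarithmic barriers for linear, convex
quadratic, second-order cone and semidefinite constraints, and their sums. The
algorithm does not know the $\rho_i$ or the $w_i$.

\begin{lem}\label{lem:long}
With a domain test, a bracket can be found with $O(\log P)$ queries. If $\phi$
is real-rooted, a bracket can be found with $O(\log(2\nu)\log P)$ queries, all
in $\intr K$. In both cases each query costs $O(n)$ further operations.
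\end{lem}
\begin{proof}
We may assume $\psi'(0)<0$. Let $(t_-,t_+)$ be the domain of $\psi$, and let
$d(t)=\min\{t-t_-,\,t_+-t\}$. By (F1) we have $\psi''(t)\ge d(t)^{-2}$, so
$d(0)\ge1/P$. If $t\ge0$ and $\psi'(t)\le0$, then
\[
P\ge\psi'(t)-\psi'(0)\ge\int_0^t\frac{ds}{(t_+-s)^2}\ge\frac1{t_+-t}-P.
\]
Hence
\begin{equation}\label{eq:depth}
d(t)\ge\frac1{2P}\qquad\text{whenever }t\ge0\text{ and }\psi'(t)\le0.
\end{equation}

With a domain test, first check whether $(1,1)$ is a bracket. If not, bisect
$[0,1]$, keeping $\psi'(a)<0$ and keeping $b$ either infeasible or such that
$\psi'(b)\ge0$. Once $b-a\le\delta/P$, the point $b$ is feasible by
\eqref{eq:depth}. Since $|\psi'(a)|\le P$, condition \eqref{eq:bracket} holds.

Now let $\phi$ be real-rooted, and let $t\ge0$ satisfy $\psi'(t)<0$. We show how
to estimate $d(t)$. The definition, applied at $\vx+t(\vz-\vx)$, gives
\[
\psi'(t+s)=\alpha'+\sum_i\frac{w_i\rho_i}{1-\rho_is}
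\]
for some constant $\alpha'$. Since $\psi$ blows up exactly at $t_\pm$, we have
$\rho:=\max_i|\rho_i|=1/d(t)$. Lemma~\ref{lem:contain} gives
$\sum_iw_i\rho_i^2=\psi''(t)\le16\nu^2\rho^2$. Let $k$ be the least even integer
with $2^k\ge16\nu^2$, and query $\psi'(t+s_j)$ at $s_j=j/(4kP)$ for
$j=1,\dots,k$. By \eqref{eq:depth}, these points are feasible and
$|\rho_is_j|\le1/2$. The divided difference of the $k$ values, which takes
$O(k)$ operations at equally spaced nodes, is
\[
S=\sum_i\frac{w_i\rho_i^k}{\prod_{j=1}^k(1-\rho_is_j)}.
\]
All terms are nonnegative, so
$(2\rho/3)^k\le S\le2^k\rho^{k-2}\cdot16\nu^2\rho^2\le(4\rho)^k$. Therefore
$\frac13S^{-1/k}$ lies between $d(t)/12$ and $d(t)/2$.

Starting at $t=0$, repeat $t\leftarrow\min\{1,\,t+\frac13S^{-1/k}\}$ until $t=1$
or $\psi'(t)\ge0$. Each step but the last starts with $1/(2P)\le d(t)\le12$. It
either multiplies the increasing quantity $t-t_-=d(t)$ by at least $13/12$, or
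multiplies the decreasing quantity $t_+-t=d(t)$ by at most $11/12$. So there are
$O(\log P)$ steps. Either $(1,1)$ is a bracket, or $\psi'$ changes sign in the
last step. That step is a feasible interval, and we bisect it as before.
\end{proof}

\section{Path Following with Cutting Planes}\label{sec:path}

\subsection{Halving the Centrality Parameter}

Let $L=\log(2n\nu)$. Suppose we have a $\mu$-central point $\vx_0$ and a matrix
$\mA$ that approximates $\mH_{\vx_0}$. Let $f=g_{\mu/2}$, with minimizer
$\vx^\star$. We run the method of Theorem~\ref{thm:cpm} in coordinates where
$\vx_0$ is the origin and $\|\cdot\|_{\mA}$ is the Euclidean norm. With $M$ its
bound on the number of queries, we set
\[
R=10\nu,\qquad r=\frac{\delta}{21\nu},\qquad
\theta=\frac{\delta}{5\nu(M+1)},\qquad P=\frac{400\nu^3}{\theta}.
\]
Thus $M=O(nL)$ and $\log P=O(L)$.

\begin{algorithm}[h]
\begin{algorithmic}[1]
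\Procedure{Recenter}{$\vx_0,\mA,\mu$}
\State $\vx=\vx_0$
\For{each query $\vz$ of the cutting plane method}
\If{$\|\vz-\vx_0\|_{\mA}>R$} reply $\mA(\vz-\vx_0)$
\Else
\State $\vx\leftarrow(1-\theta)\vx+\theta\vx_0$ \Comment{retreat from the boundary}
\State find a bracket $(a,b)$ for $\vx$ and $\vz$
\State $\vy=\vx+b(\vz-\vx)$, then $\vx\leftarrow\vx+a(\vz-\vx)$
\If{$\nabla f(\vy)=\vo$} set $\vx=\vy$ and leave the loop
\Else{} reply $\nabla f(\vy)$
\EndIf
\EndIf
\EndFor
\State \Return $(1-\theta)\vx+\theta\vx_0$ \Comment{a final retreat}
\EndProcedure
\end{algorithmic}
\caption{One long step along the central path.\label{alg:recenter}}
\end{algorithm}

\begin{lem}\label{lem:safe}
In Algorithm~\ref{alg:recenter}, every line search satisfies \eqref{eq:promise},
and all the retreats together raise $f(\vx)$ by at most $\delta$. The returned
point $\vx'$ satisfies $P^{-2}\mA\preceq\mH_{\vx'}\preceq P^2\mA$.
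\end{lem}
\begin{proof}
By convexity and the definition of a bracket, we always have
$\|\vx-\vx_0\|_{\mA}\le R$ and $f(\vx)\le f(\vx_0)$. By Lemma~\ref{lem:central},
each of the at most $M+1$ retreats raises $f(\vx)$ by at most
$\theta(f(\vx_0)-f(\vx))\le5\nu\theta$. This proves the second claim.

Let $B=\{\vu:\|\vu-\vx_0\|_{\mA}\le1/3\}$. Every $\vu\in B$ has
$\|\vu-\vx_0\|_{\vx_0}\le1/2$, so $B\subseteq K$. Right after a retreat we
therefore have $\vx+\theta(B-\vx_0)\subseteq K$, and Lemma~\ref{lem:contain}
gives
\begin{equation}\label{eq:upper}
\|\vh\|_{\vx}\le\frac{12\nu}{\theta}\|\vh\|_{\mA}\qquad\text{for all }\vh.
\end{equation}
For $\vh=\vz-\vx$ we have $\|\vh\|_{\mA}\le20\nu$. Hence
$\|\vh\|_{\vx}\le240\nu^2/\theta$ and $\|\vh\|_{\vx_0}\le29\nu$. Since $\vx_0$
is $\mu$-central, $\|\vc/\mu\|_{\vx_0}^*\le\frac14+\sqrt\nu$, so
\[
|\ip{\nabla f(\vx)}{\vh}|\le\sqrt\nu\,\|\vh\|_{\vx}
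+2\big(\tfrac14+\sqrt\nu\big)\|\vh\|_{\vx_0}\le P.
\]
This proves \eqref{eq:promise}.

The upper bound on $\mH_{\vx'}$ follows from \eqref{eq:upper}. For the lower
bound, note that $\|\vx'-\vx_0\|_{\vx_0}<15\nu$, so the point
$\vx''=\vx_0-(\vx'-\vx_0)/(15\nu)$ lies in $K$. We have
$\vx_0=\lambda\vx'+(1-\lambda)\vx''$ with $\lambda=1/(15\nu+1)$. By (F1),
$\vx_0\pm\lambda\vh/\|\vh\|_{\vx'}\in K$ for every $\vh\ne\vo$.
Lemma~\ref{lem:contain} now gives $\|\vh\|_{\vx_0}\le64\nu^2\|\vh\|_{\vx'}$, and
so $\|\vh\|_{\mA}\le P\|\vh\|_{\vx'}$.
\end{proof}

\begin{lem}\label{lem:correct}
If the cutting plane method meets its guarantee, then the returned point
satisfies $\|\nabla f(\vx')\|_{\vx'}^*\le1/8$.
\end{lem}
\begin{proof}
We first find a ball of near-minimizers. For $\vu$ in the ball $B$ above, (F1)
and Lemma~\ref{lem:central} give
\[
f(\vu)\le f(\vx_0)+\tfrac12\big(\tfrac12+\sqrt\nu\big)+\tfrac12
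\le f(\vx^\star)+7\nu.
\]
Let $\eta=\delta/(7\nu)$ and $B^\star=(1-\eta)\vx^\star+\eta B$. This is a ball
of radius $r$ in the norm $\|\cdot\|_{\mA}$, and $f\le f(\vx^\star)+\delta$ on
it. Since $\|\vx^\star-\vx_0\|_{\mA}\le8\sqrt{3/2}\,\nu<R$, it lies in the ball
of radius $R$ about $\vx_0$.

We claim that $f(\vx)\le f(\vx^\star)+2\delta$ at some moment. This is clear if
the loop is left early. Otherwise, by Theorem~\ref{thm:cpm}, some reply cuts off
a point $\vu\in B^\star$. Replies of the form $\mA(\vz-\vx_0)$ keep the whole
ball of radius $R$, so in some iteration $\ip{\nabla f(\vy)}{\vu-\vz}>0$. In
that iteration $\ip{\nabla f(\vy)}{\vz-\vy}=(1-b)\psi'(b)\ge0$. Therefore
\[
f(\vy)\le f(\vu)-\ip{\nabla f(\vy)}{\vu-\vy}<f(\vu)\le f(\vx^\star)+\delta.
\]
The iterate produced by this line search has $f(\vx)\le f(\vy)+\delta$, which
proves the claim.

Later line searches do not raise $f(\vx)$, and later retreats raise it by at
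most $\delta$. So $f(\vx')-f(\vx^\star)\le3\delta=0.006<\frac18-\log\frac98$,
and (F4) finishes the proof.
\end{proof}

\begin{lem}\label{lem:count}
Algorithm~\ref{alg:recenter} makes $O((n+\sqrt{n\nu})L)$ queries when it uses
Lemma~\ref{lem:walk}. When it uses Lemma~\ref{lem:long}, it makes $O(nL^2)$
queries with a domain test, and $O(nL^3)$ queries for a real-rooted barrier.
\end{lem}
\begin{proof}
There are at most $M$ line searches, which gives the last two bounds. For the
first, let $\Delta_k\ge0$ be the decrease of $f(\vx)$ in the $k$th line search.
By Lemmas~\ref{lem:central} and~\ref{lem:safe}, $\sum_k\Delta_k\le5\nu+\delta$.
By Lemma~\ref{lem:walk} and Cauchy--Schwarz, the number of queries is
\[
O\Big(M+\sum_k\sqrt{\Delta_k\log P}\Big)=O\big(M+\sqrt{M\nu\log P}\big)
=O\big((n+\sqrt{n\nu})L\big).\qedhere
\]
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{thm:main}
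Let $\phi$ be a $\nu$-self-concordant barrier for a convex body
$K\subseteq\R^n$, and let $L=\log(2n\nu)$. Given the input described in
Section~\ref{sec:prelim}, we can find an $\eps$-solution with
\[
Q=O\big((n+\sqrt{n\nu})\,L\log(\nu/\eps)\big)
\]
gradient queries, all in $\intr K$, and $O(nQ+n^3L\log(\nu/\eps))$ further
operations. With a domain test we may take $Q=O(nL^2\log(\nu/\eps))$. For a
real-rooted barrier we may take $Q=O(nL^3\log(\nu/\eps))$, again with all
queries in $\intr K$.

The output is always correct, and the bounds hold in expectation. A
deterministic algorithm attains the same bounds with $n^{\omega+1}$ in place of
$n^3$.
\end{thm}
\begin{proof}
Compute an approximation $\mA$ of $\mH_{\vy_0}$ by Lemma~\ref{lem:hess}, and set
$\mu_0=10\|\vc\|_{\mA^{-1}}$. Then
$8\|\vc\|_{\vy_0}^*\le\mu_0\le15\|\vc\|_{\vy_0}^*$. In particular $\vy_0$ is
$\mu_0$-central. By (F1), $W\ge2\|\vc\|_{\vy_0}^*$, so $\mu_0\le7.5W$.

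In each phase we hold a $\mu$-central point and an approximation of its Hessian.
We run Algorithm~\ref{alg:recenter} to obtain $\vx'$. By Lemma~\ref{lem:safe},
we may apply Lemma~\ref{lem:hess} with $\kappa=P^2$, which yields an
approximation $\mA'$ of $\mH_{\vx'}$. We accept if
$\|\nabla g_{\mu/2}(\vx')\|_{(\mA')^{-1}}\le1/5$, and otherwise repeat the
phase. An accepted point is $(\mu/2)$-central, because $\sqrt{3/2}/5<1/4$. If
the cutting plane method meets its guarantee, we accept by
Lemma~\ref{lem:correct}, because $\sqrt2/8<1/5$. So a phase takes one attempt
with the method of \cite{Vai96}, and $O(1)$ attempts in expectation with that of
\cite{JLSW20}. Lemmas~\ref{lem:safe} and~\ref{lem:count} hold for failed
attempts too.

By Lemma~\ref{lem:central}, after $\lceil\log_2(23\nu/\eps)\rceil$ phases we
have an $\eps$-solution. Lemmas~\ref{lem:hess} and~\ref{lem:count} give the
query bounds. Besides the cutting plane method, an attempt spends $O(n^3)$
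operations on factoring $\mA$ and computing $\mA'$, and $O(n^2)$ per cut on
changing coordinates. The line searches run in the original coordinates, at
$O(n)$ operations per query.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\begin{thm}\label{thm:lower}
There is an absolute constant $C$ such that the following holds for $n\ge3$,
$\nu\ge197$ and $0<\eps\le n^{-C}$. Suppose a deterministic algorithm finds an
$\eps$-solution for every $\nu$-self-concordant barrier in $\R^n$. Then in the
worst case it makes
\begin{enumerate}
\item $\Omega(n\log(1/\eps)/\log n)$ queries, even with a domain test;
\item $\Omega(\sqrt\nu\log(1/\eps))$ queries, if it may query only interior
points.
\end{enumerate}
Both bounds hold even if $\vy_0$ minimizes $\phi$ and $\mH_{\vy_0}$ is given.
\end{thm}

In both proofs we write points as $(t,\vx)\in\R\times\R^m$ with $m=n-1$, and the
objective is $t$.

\subsection{Dependence on the Dimension}

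Write $\sigma=\log(1/t)$. A \emph{tube} consists of smooth families of
invertible $m\times m$ matrices $\mM(\sigma)$ and of vectors
$\vz(\sigma)\in\R^m$. We require $\mM=\mI$ and $\vz=\vo$ for $\sigma\le0$, and
that the derivatives of order $j=1,2,3$ satisfy
\begin{equation}\label{eq:slow}
\|\mM^{(j)}(\sigma)\mM(\sigma)^{-1}\|\le\delta_0,\qquad
\|\mM(\sigma)\vz^{(j)}(\sigma)\|\le\delta_0e^{-\sigma/4}.
\end{equation}
Here the norms are Euclidean and spectral, and $\delta_0$ is a small absolute
constant. Define
\[
q(t,\vx)=\|\mM(\sigma)(\vx-\vz(\sigma))\|^2-\sqrt t,\qquad
D=\{(t,\vx):t>0,\ q(t,\vx)<0\}.
\]

\begin{lem}\label{lem:tube}
If $\delta_0$ is small enough, then for every tube the set $D$ is convex and is
closed under increasing $t$. Moreover, $\phi=-196\log(-q)-\log(2-t)$ is a
$197$-self-concordant barrier for the convex body
$K=\overline{D\cap\{t<2\}}$.
\end{lem}

The proof is in Appendix~\ref{app:tube}. For every tube, $t$ ranges over $[0,2]$
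on $K$, the minimizer of $\phi$ is $(196/99,\vo)$, and the Hessian there is the
same. So the input reveals nothing about the tube.

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 1]
We build the tube in epochs $[\sigma_k,\sigma_{k+1}]$, where $\sigma_0=0$, and
write $t_k=e^{-\sigma_k}$. The tube will be constant near each $\sigma_k$, with
values $\mM_k$ and $\vz_k$.

\paragraph{A linear system.}
Let $\mL$ be the Laplacian of the path on $m$ vertices. It is tridiagonal, and
$0\preceq\mL\preceq4\mI$. Put $\mT_\lambda=\mI+\lambda\mL$, $\Lambda=4m^3$ and
$\vze=\mT_\Lambda^{-1}\ve_1$. Then $\ip{\vze}{\mT_\Lambda\vze}=\zeta_1\le1$, so
$\sum_i(\zeta_i-\zeta_{i+1})^2\le1/\Lambda$. This gives
$|\zeta_i-\zeta_m|\le1/(2m)$ for all $i$. Also $\sum_i\zeta_i=1$, because $\mL$
annihilates the all-ones vector. Hence $\zeta_m\ge1/(2m)$.

\paragraph{One epoch.}
For an orthogonal matrix $\mU$ to be chosen later, extend the tube past
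$\sigma_k$ by
\[
\mM(\sigma)=\mU\mT_{\lambda(\sigma)}^{1/2}\mU^\top\mM_k,\qquad
\vz(\sigma)=\vz_k+\beta(\sigma)\mM_k^{-1}\mU\vze.
\]
The smooth nondecreasing functions $\lambda$ and $\beta$ vanish near $\sigma_k$.
They change in three stages, governed by a small absolute constant $\delta_1$.
\begin{enumerate}
\item Over an interval of length $O(\log n)$, $\lambda$ rises to $\Lambda$, with
the first three derivatives of $\log(1+\lambda)$ at most $\delta_1$ in absolute
value.
\item Over a unit interval ending at $\bar\sigma$, $\beta$ rises to
$\bar\beta=\delta_1e^{-\bar\sigma/4}$, with its first three derivatives
$O(\bar\beta)$.
\item Both stay constant until
$\sigma_{k+1}=\bar\sigma+4\log(2m/\delta_1)+1$.
\end{enumerate}
In stage 1, $|\lambda^{(j)}|=O(\delta_1)(1+\lambda)$. Each eigenvalue $\ell$ of
$\mL$ satisfies $\ell(1+\lambda)\le4(1+\lambda\ell)$. So the eigenvalue
$w=\sqrt{1+\lambda\ell}$ of $\mT_\lambda^{1/2}$ satisfies
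$|w^{(j)}|=O(\delta_1)w$. In stage 2,
$\|\mM\vz^{(j)}\|\le|\beta^{(j)}|=O(\delta_1)e^{-\sigma/4}$. Thus
\eqref{eq:slow} holds if $\delta_1$ is small enough, and the epoch has length
$O(\log n)$.

Put $\vxi=\mU^\top\mM_k(\vx-\vz_k)$. Since $\beta\ne0$ only when
$\lambda=\Lambda$, throughout the epoch we have
\begin{equation}\label{eq:chain}
q=\ip{\vxi-\beta\vze}{\mT_\lambda(\vxi-\beta\vze)}-\sqrt t
=\ip{\vxi}{\mT_\lambda\vxi}-2\beta\xi_1+\beta^2\zeta_1-\sqrt t.
\end{equation}
If $\xi_m=0$, then
$q(t_{k+1},\vx)\ge(\bar\beta/(2m))^2-\sqrt{t_{k+1}}>0$. By
Lemma~\ref{lem:tube}, however the tube is continued,
\begin{equation}\label{eq:miss}
\xi_m=0\text{ and }t\le t_{k+1}\quad\Longrightarrow\quad(t,\vx)\notin K.
\end{equation}

\paragraph{The adversary.}
In each epoch we answer $\lfloor m/2\rfloor$ queries, choosing the columns
$\vu_1,\vu_2,\dots$ of $\mU$ as we go. Let $(t,\vx)$ be the $i$th query of the
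epoch. Choose the next orthonormal column $\vu_{2i-1}$ so that
$\mM_k(\vx-\vz_k)$ lies in the span of $\vu_1,\dots,\vu_{2i-1}$. Then choose
$\vu_{2i}$ to be any unit vector orthogonal to these. The vector $\vxi$ is
supported on its first $2i-1\le m-1$ coordinates, whatever the later columns
are.

If $t\ge t_k$, the answer is fixed by the earlier epochs. If $t\le t_{k+1}$, the
point is infeasible by \eqref{eq:miss}. Otherwise we use \eqref{eq:chain}. Since
$\mT_\lambda$ is tridiagonal, $\nabla_{\vxi}q$ is supported on its first $2i$
coordinates. So the value and gradient of $q$ at the query depend on $\mU$ only
through $\vu_1,\dots,\vu_{2i}$. In all cases the answer is consistent with every
later choice. At the end of the epoch we complete $\mU$ arbitrarily, and after
the last epoch we keep the tube constant.

Treat the output as one more query. If the algorithm makes fewer than
$k\lfloor m/2\rfloor$ queries, then its output is infeasible or has $t>t_k$.
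Since $t_k\ge n^{-O(k)}$, we can choose $k=\Omega(\log(1/\eps)/\log n)$ with
$t_k\ge2\eps$. The output is then not an $\eps$-solution.
\end{proof}

\subsection{Dependence on the Barrier Parameter}

Here the algorithm cannot hurry, because a wall may stand just beyond the points
it has seen.

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 2]
Let $w=(\nu-2)/2\ge36$, and let $\phi_0(t)=-w\log t-w\log(2-t)$. Define
$\chi(u)=\sum_{k\ge4}(1-u)^k/k$ for $0<u\le1$, and $\chi(u)=0$ for $u\ge1$. This
function is $C^3$ and tends to $\infty$ at $0$. On $(0,1]$,
\[
\chi'(u)=-(1-u)^3/u,\qquad\chi''(u)=u^{-2}-3+2u,\qquad\chi'''(u)=2-2u^{-3}.
\]
For $0<b\le1$, put $a=(1-3/\sqrt w)b$ and
$\phi_b(t)=\phi_0(t)+\chi\big(\frac{t-a}{b-a}\big)$.

We claim that $\phi_b$ is a $(2w+1)$-self-concordant barrier for $[a,2]$. On
$[b,2)$ it equals $\phi_0$. On $(a,b]$, let $p=\phi_0''(t)/2$ and $s=1/(t-a)$.
Then $p\ge w/(2b^2)\ge3/(b-a)^2$, so $\phi_b''\ge p+s^2$. Since
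$|\phi_0'''|\le2w^{-1/2}(2p)^{3/2}$ and $|\phi_0'|\le\sqrt{2wp}$, we get
\[
|\phi_b'''|\le2p^{3/2}+2s^3\le2(\phi_b'')^{3/2},\qquad
|\phi_b'|\le\sqrt{2wp}+s\le\sqrt{(2w+1)\phi_b''}.
\]
This proves the claim. Adding $-\log(1-\|\vx\|^2)$ to $\phi_0$ or $\phi_b$ gives
a $\nu$-self-concordant barrier in $\R^n$. All these barriers are minimized at
$(1,\vo)$, and have the same Hessian there.

Run the algorithm on the barrier built from $\phi_0$. At any moment, let $b$ be
the minimum of $1$ and the $t$-coordinates queried so far. The barrier built
from $\phi_b$ would have given the same answers. So the next query, or the
output, must have $t\ge(1-3/\sqrt w)b$. After $N$ queries the output thus has
\[
t\ge(1-3/\sqrt w)^{N+1}\ge e^{-6(N+1)/\sqrt w}.
\]
An $\eps$-solution has $t\le2\eps$, so
$N+1\ge\frac{\sqrt w}{6}\log\frac1{2\eps}$.
\end{proof}

\appendix

\section{Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

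\subsection{Proof of Lemma~\ref{lem:contain}}
\begin{proof}
Let $r=\|\vy-\vx\|_{\vx}$ and $\vu=(\vx+\vy)/2$. By (F3) at $\vu$, and then (F2)
for the pair $\vx,\vu$,
\[
2\nu\ge\ip{\nabla\phi(\vu)}{\vy-\vx}\ge\ip{\nabla\phi(\vx)}{\vy-\vx}+\frac{r^2}{2+r}.
\]
The first claim follows from $r^2/(2+r)\ge r-2$ and $\nu\ge1$. For the second,
take $\vy=\vx\pm\vh$ with the sign that makes the inner product nonnegative.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:hess}}
\begin{proof}
Change coordinates so that $\mA=\mI$, and let $\tau=1/(6n\kappa^3)$. Let $\mG$
be the matrix with columns $(\nabla\phi(\vy+\tau\ve_i)-\nabla\phi(\vy))/\tau$.
Since $\|\tau\ve_i\|_{\vy}\le\tau\sqrt\kappa\le1/6$, (F1) shows that the queries
are feasible. It also shows that on each segment $[\vy,\vy+\tau\ve_i]$ the
Hessian is within $3\tau\kappa^{3/2}$ of $\mH_{\vy}$ in spectral norm. Hence
$\|\mG-\mH_{\vy}\|_F\le3\sqrt n\,\tau\kappa^{3/2}\le1/(2\kappa)$. Because
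$\mH_{\vy}\succeq\mI/\kappa$, the matrix $(\mG+\mG^\top)/2$ approximates
$\mH_{\vy}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:central}}
\begin{proof}
Let $\vy$ minimize $\ip{\vc}{\cdot}$ over $K$. Put $r=\|\vy-\vx_0\|_{\vx_0}$ and
$\gamma=\ip{\vc}{\vx_0-\vy}/\mu\ge0$. Centrality gives
$\ip{\nabla\phi(\vx_0)}{\vy-\vx_0}\ge\gamma-r/4$. So $r\le16\nu/3$ by
Lemma~\ref{lem:contain}, and $\gamma\le\nu+r/4\le3\nu$ by (F3).

Next, $\nabla f=2\nabla g_\mu-\nabla\phi$, which gives the bound on
$\|\nabla f(\vx_0)\|_{\vx_0}^*$. With $r=\|\vx^\star-\vx_0\|_{\vx_0}$, convexity
gives
\[
0\le f(\vx_0)-f(\vx^\star)\le-\ip{\nabla f(\vx_0)}{\vx^\star-\vx_0}
\le\frac r2+\ip{\nabla\phi(\vx_0)}{\vx^\star-\vx_0}.
\]
Lemma~\ref{lem:contain} then yields $r\le4\nu+r/2$, that is, $r\le8\nu$. By (F3)
the right-hand side is at most $5\nu$.
\end{proof}

\section{Proof of Lemma~\ref{lem:tube}}\label{app:tube}
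\begin{proof}
Fix a point of $D$ with first coordinate $t_*=e^{-\sigma_*}$. Introduce affine
coordinates $(a,\vb)$ by $t=t_*(1+a)$ and
$\vx=\vz(\sigma_*)+t_*^{1/4}\mM(\sigma_*)^{-1}\vb$. Our point has $a=0$ and
$\|\vb\|<1$. With $\sigma=\sigma_*-\log(1+a)$, we can write
\[
\hat q:=q/\sqrt{t_*}=\|\mN(a)(\vb-\vv(a))\|^2-\sqrt{1+a},
\]
where $\mN(a)=\mM(\sigma)\mM(\sigma_*)^{-1}$ and
$\vv(a)=t_*^{-1/4}\mM(\sigma_*)(\vz(\sigma)-\vz(\sigma_*))$. Here $\mN(0)=\mI$
and $\vv(0)=\vo$. By \eqref{eq:slow}, the first three derivatives of $\mN$ and
$\vv$ at $0$ have norm $O(\delta_0)$.

Consequently, at our point, the second and third derivatives of $\hat q$ in any
unit direction differ by $O(\delta_0)$ from those of $\|\vb\|^2-\sqrt{1+a}$. The
implied constant does not depend on the dimension. The latter function has
Hessian at least $\mI/4$ and third derivative of norm $3/8$. So for small
$\delta_0$ and all $\vh$,
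\[
D^2\hat q[\vh,\vh]\ge\|\vh\|^2/8,\qquad
|D^3\hat q[\vh,\vh,\vh]|\le\|\vh\|^3\le23\big(D^2\hat q[\vh,\vh]\big)^{3/2}.
\]
Let $F=-\log(-q)$ and $u=-\hat q\in(0,1]$. Put $\alpha=D\hat q[\vh]/u$ and
$\beta=D^2\hat q[\vh,\vh]/u$. Then $DF[\vh]=\alpha$ and
$D^2F[\vh,\vh]=\alpha^2+\beta$, and
\[
|D^3F[\vh,\vh,\vh]|\le2|\alpha|^3+3|\alpha|\beta+23\sqrt u\,\beta^{3/2}
\le28(\alpha^2+\beta)^{3/2}.
\]
Hence $196F$ satisfies both barrier inequalities with parameter $196$. Adding
$-\log(2-t)$ raises the parameter by $1$.

It remains to check the geometry. The set $D$ is open and path-connected, since
its cross-sections are ellipsoids about a continuous curve. On $D$ the function
$F$ has a positive definite Hessian. It tends to $\infty$ at $\partial D$,
including where $t\to0$, because $-q\le\sqrt t$. Its sublevel sets are therefore
closed and locally convex. The Tietze--Nakajima theorem \cite{Val64} states that
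a closed, connected, locally convex subset of $\R^n$ is convex. So each
connected component of a sublevel set is convex. Any two points of $D$ lie in
one such component, and hence $D$ is convex.

The open convex set $D$ contains the ray $\{(t,\vo):t\ge1\}$, so it is closed
under increasing $t$. In particular, all cross-sections with $t<2$ lie inside
the one at $t=2$, and $K$ is bounded.
\end{proof}

\begin{thebibliography}{JLSW20}\small

\bibitem[AGV22]{AGV22} X.~Allamigeon, S.~Gaubert and N.~Vandame.
No self-concordant barrier interior point method is strongly polynomial.
\emph{STOC}, 2022. arXiv:2201.02186.

\bibitem[BN07]{BN07} W.~Ben-Ameur and J.~Neto.
Acceleration of cutting-plane and column generation algorithms: applications to
network design. \emph{Networks} 49, 2007.

\bibitem[CBP21]{CBP21} A.~Carderera, M.~Besan\c{c}on and S.~Pokutta.
Scalable Frank-Wolfe on generalized self-concordant functions via simple steps.
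arXiv:2105.13913.

\bibitem[DCJ23]{DCJ23} N.~Doikov, E.~M.~Chayti and M.~Jaggi.
Second-order optimization with lazy Hessians. \emph{ICML}, 2023.

\bibitem[DH07]{DH07} J.~Dunagan and N.~J.~A.~Harvey.
Iteratively constructing preconditioners via the conjugate gradient method.
\emph{STOC}, 2007.

\bibitem[JLSW20]{JLSW20} H.~Jiang, Y.~T.~Lee, Z.~Song and S.~C.-w.~Wong.
An improved cutting plane method for convex optimization, convex-concave games
and its applications. \emph{STOC}, 2020. arXiv:2004.04250.

\bibitem[LLV20]{LLV20} A.~Laddha, Y.~T.~Lee and S.~Vempala.
Strong self-concordance and sampling. \emph{STOC}, 2020.

\bibitem[LSW15]{LSW15} Y.~T.~Lee, A.~Sidford and S.~C.-w.~Wong.
A faster cutting plane method and its implications for combinatorial and convex
optimization. \emph{FOCS}, 2015.

\bibitem[LV16]{LV16} A.~Louis and S.~Vempala.
Accelerated Newton iteration: roots of black box polynomials and matrix
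eigenvalues. \emph{FOCS}, 2016. arXiv:1511.03186.

\bibitem[LY21]{LY21} Y.~T.~Lee and M.-C.~Yue.
Universal barrier is $n$-self-concordant. \emph{Math. Oper. Res.} 46, 2021.

\bibitem[MP26]{MP26} A.~Mokhtari and F.~Patitucci.
Improved gradient complexity for quasi-Newton proximal extragradient methods via
certified curvature reuse. arXiv:2610.40608.

\bibitem[Nes18]{Nes18} Yu.~Nesterov.
\emph{Lectures on Convex Optimization}. Springer, 2018.

\bibitem[NN94]{NN94} Yu.~Nesterov and A.~Nemirovskii.
\emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem[NN08]{NN08} Yu.~Nesterov and A.~Nemirovski.
Primal central paths and Riemannian distances for convex sets.
\emph{Found. Comput. Math.} 8, 2008.

\bibitem[NY83]{NY83} A.~Nemirovski and D.~Yudin.
\emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem[Por20]{Por20} D.~Porumbel.
Projective cutting-planes. \emph{SIAM J. Optim.} 30, 2020.

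\bibitem[Vai96]{Vai96} P.~M.~Vaidya.
A new algorithm for minimizing convex functions over convex sets.
\emph{Math. Program.} 73, 1996.

\bibitem[Val64]{Val64} F.~A.~Valentine.
\emph{Convex Sets}. McGraw-Hill, 1964.

\bibitem[Vla23]{Vla23} A.~Vladu.
Interior point methods with a gradient oracle. \emph{STOC}, 2023.
arXiv:2304.04550.

\end{thebibliography}
\end{document}
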